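\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
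\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Loci of rational curves and uniruled divisors]{Loci of rational curves and uniruled divisors on deformations of generalized Kummer varieties and Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every polarization type and every $k$, we compute the dimension of the locus covered by the rational curves of degree at most $k$ on a general polarized deformation of a generalized Kummer variety, or of a Hilbert scheme of points on a $K3$ surface. This determines the least multiple of the primitive curve class which rules a divisor. In dimension $2n$ this multiple is $O(n^{3/4})$, and the exponent is optimal. We also obtain cases of Voisin's conjecture on coisotropic subvarieties in higher codimension.
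\end{abstract}
\maketitle

\section{Introduction}

Our aim is to give an optimal form of the existence theorem for uniruled divisors of Mongardi and Pacienza \cite[Theorem 1.2]{MP}, as far as the degree of the ruling is concerned, and to extend it to uniruled subvarieties of higher codimension. The method applies to both infinite series of irreducible holomorphic symplectic varieties. So let $X$ have dimension $2n\geq 4$, and put
$$
w=2n+2\ \text{ if $X$ is of $K_n(A)$-type},\qquad w=2n-2\ \text{ if $X$ is of $K3^{[n]}$-type}.
$$
The Beauville--Bogomolov form $q$ embeds $H^2(X,\Z)$ in $H_2(X,\Z)$. The quotient is cyclic of order $w$, with a generator which is canonical up to sign. A class $\alpha\in H_2(X,\Z)$ thus has a \emph{residue} $\rho\in\{0,\dots,w-1\}$, and everything is governed by the integer
$$
e(\alpha):=\frac{\rho(w-\rho)}{w}-q(\alpha),
$$
which does not depend on the sign of the generator.

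Let $H$ be a polarization on $X$, and let $\beta\in H_2(X,\Z)$ be the primitive class which is a positive multiple of $H$. For $k\geq1$, let $Z_k(X)\subset X$ be the union of all rational curves $R$ with $H\cdot R\leq k\,H\cdot\beta$. It is a closed subset. Set
$$
c_k:=\max\Big\{1,\ \min_{1\leq j\leq k}e(j\beta)-1\Big\}.
$$

\begin{thm}\label{thm:locus}
For every $(X,H)$ as above and every $k\geq 1$ we have $\codim Z_k(X)\leq c_k$. Equality holds for the general member of every connected component of the moduli space of polarized varieties.
\end{thm}

For instance, take $X$ general of $K_{28}(A)$-type with $q(\beta)=2/29$ and residue $24$. Then $Z_1,\dots,Z_5$ have codimensions $13,7,7,7,1$. For divisors the result reads as follows.

\begin{thm}\label{thm:divisor}
Let $k_0$ be the least positive integer such that $e(k_0\beta)\leq 2$.
\begin{enumerate}
\item[(i)] For every $(X,H)$, a multiple of $H$ is linearly equivalent to a sum of divisors covered by rational curves of degree at most $k_0\,H\cdot\beta$.
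\item[(ii)] If $(X,H)$ is general, rational curves of smaller degree do not cover any divisor.
\item[(iii)] One always has $k_0\leq 2w^{3/4}$. In each of the two series there are infinitely many $n$ for which some polarization has $k_0\geq w^{3/4}/6$.
\end{enumerate}
\end{thm}

Let $S_iX$ be the set of points whose orbit under rational equivalence has dimension at least $i$. Voisin conjectured that $\dim S_iX=2n-i$ for all $i\leq n$ \cite[Conjecture 0.4]{V}.

\begin{cor}\label{cor:voisin}
For every $(X,H)$ and every $k\geq1$, Voisin's conjecture holds for $X$ and $i=c_k$.
\end{cor}

The original statement of \cite{MP} was amended in \cite{MPerr}: curves of the primitive class $\beta$ rule a divisor in some $|mH|$, outside finitely many components of the moduli space. For $K3^{[n]}$-type, Oberdieck, Shen and Yin \cite{OSY} found exactly when $\beta$ rules a divisor on the very general $X$. Charles, Mongardi and Pacienza \cite{CMP} constructed these divisors geometrically. They also treated the remaining components for $n\leq13$ with non-primitive classes, and showed in some cases that primitive curves cover a locus of codimension two. Loci of higher codimension covered by primitive curves were constructed, in both series, by Knutsen, Lelli-Chiesa and Mongardi \cite{KLM2}. Later, ample uniruled divisors were obtained on all components by regeneration \cite{MPreg}, without control of the class of the ruling. For $K3^{[n]}$-type, parts (i) and (ii) of Theorem \ref{thm:divisor} are closely related to Oberdieck's multiple cover formula \cite{Ob1}. We use no Gromov--Witten theory.

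The proofs present a rational curve in a moduli space as a pencil of extensions of two fixed objects, in the spirit of Lazarsfeld's construction \cite{Laz} and of \cite{KLM2}. The use of rank two lattices and of lattice polygons to control stability comes from the work of Yoshioka \cite{Y1,Y2} and Bayer--Macr\`i \cite{BM}. To pass from primitive to non-primitive classes we use an elementary form of the universality of tautological integrals, for which see Markman \cite{Ma2} and Oberdieck \cite{Ob2}. We do not determine the least multiple of $H$ in Theorem \ref{thm:divisor}, nor which classes $k\beta$ with $k>k_0$ are represented by irreducible ruling curves. We do not prove Voisin's conjecture for the other values of $i$.

\section{Preliminaries}

We work over $\C$. Let $S$ be an abelian or a projective $K3$ surface. Its Mukai lattice $\widetilde\Lambda=H^{2*}(S,\Z)$ has the form $(r,D,s)^2=D^2-2rs$, and $\chi(E,F)=-v(E)\cdot v(F)$. We write $\pt=(0,0,1)$, and $\pi$ always denotes a projection onto $S$.

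Let $v$ be a primitive Mukai vector with $v^2>0$. The moduli space $M(v)$ of stable sheaves (of positive rank), or of stable objects, for a generic stability condition is an irreducible smooth projective symplectic variety of dimension $v^2+2$. Suppose $v^2=w$, and let $X_v$ be a fibre of the Albanese map of $M(v)$. Then $X_v$ is of $K_n(A)$-type or of $K3^{[n]}$-type, and $H^2(X_v,\Z)\cong v^\perp$ \cite{Y1,Y2,BM}. Dually, $H_2(X_v,\Z)\cong\widetilde\Lambda/\Z v$. The image $\bar a$ of $a\in\widetilde\Lambda$ has residue $a\cdot v$ modulo $w$, and $q(\bar a)=a^2-(a\cdot v)^2/w$. Hence
\begin{equation}\label{eq:e}
e(\bar a)=a\cdot(v-a)\qquad\text{if }\ 0\leq a\cdot v\leq w.
\end{equation}
If $S$ is abelian, each rational curve in $M(v)$ lies in an Albanese fibre, and $S\times\widehat S$ permutes these fibres transitively. The rational curves of a given class therefore cover loci of the same codimension in $M(v)$ and in $X_v$.

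A morphism $f:\PP^1\to M(v)$ is given by a family $\cE$ on $S\times\PP^1$, unique up to a twist. Put $F_j=R\pi_*\cE(j)$. Then $v(F_j)=v(F_0)+jv$. By Riemann--Roch, and with the appropriate sign in the identification above, $f$ has class $\overline{v(F_j)}$. The resolution of the diagonal of $\PP^1$ gives the Beilinson triangle
\begin{equation}\label{eq:beil}
F_{j-1}\boxtimes\cO(-1)\xrightarrow{\ T_0x_0+T_1x_1\ }F_j\boxtimes\cO\longrightarrow\cE(j).
\end{equation}
Here $T_0,T_1$ are coordinates on $\PP^1$, and $x_0,x_1$ are the multiplications by $T_1,-T_0$.

We use the following form of the description of polarized parallel transport.

\begin{thm}[{\cite[Theorems 1.1 and 4.2]{MP}, \cite{Wi}; \cite[Section 9]{Ma1}, \cite[Section 2]{CMP}}]\label{thm:pt}
Parallel transport preserves residues up to sign. Let $X,X'$ be of the same deformation type, and let $\beta,\beta'$ be primitive Hodge classes in their second homology, with the same positive square and the same residue up to sign modulo $w$. Then $(X,\beta)$ is deformation equivalent to $(X',\beta')$ or to $(X',-\beta')$.
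\end{thm}

By the \emph{rank} of a $2$-form on a variety we mean its generic rank. A flat family $\cF$ of sheaves on $S$ over a smooth base defines Mukai's $2$-form $\sigma_\cF$ on the base \cite[Chapter 10]{HL}. This form commutes with base change, is additive in exact sequences, and is not changed by twisting with line bundles from the base. For a family of stable sheaves with Mukai vector $a$ it is pulled back from the symplectic form of the moduli space, so its rank is at most $a^2+2$.

\begin{rmk}\label{rmk:form}
Let $(M,\sigma)$ be a symplectic variety. On a subvariety of codimension $c$, the kernel of $\sigma$ has dimension at most $c$. Given a family $\PP^1\times T\to M$ of non-constant maps, the pull-back of $\sigma$ comes from $T$, so the curves are tangent to the kernel of $\sigma$ on the locus which they cover. It follows that this locus is a divisor if and only if the form on $T$ has rank at least $\dim M-2$. In that case the image curves are the leaves of a foliation of rank one on the divisor, and they depend on exactly $\dim M-2$ parameters.
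\end{rmk}

\begin{prop}[{\cite[Proposition 3.1]{CMP}}]\label{prop:cmp}
Let $\mathbf M$ be an irreducible component of the space of genus zero stable maps to $X$ of class $\alpha\ne0$, whose general member contracts no component. Then $\dim\mathbf M\geq2n-2$. If equality holds, every component of the relative space of stable maps which contains $\mathbf M$ dominates the Hodge locus of $\alpha$.
\end{prop}

The proof is local, and applies to the Kuranishi family of $X$.

\begin{cor}\label{cor:deform}
Suppose that $\dim\mathbf M=2n-2$ and that its curves cover a locus of codimension $c$. On every deformation $(X',\alpha')$ of $(X,\alpha)$, the genus zero stable maps of class $\alpha'$ cover a locus of codimension at most $c$.
\end{cor}

\begin{proof}
Take a component of the relative space which contains $\mathbf M$. The evaluation map on its universal curve has fibre dimension $c-1$ at a suitable point over a general point of $\mathbf M$. By semicontinuity, the conclusion holds on a non-empty open subset of the Hodge locus. Spaces of curves of bounded volume are proper over the base of a K\"ahler family \cite{Fuj}, so the conclusion is a closed analytic condition. Hodge loci are smooth, so it holds on every deformation.
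\end{proof}

In particular $\alpha'$ is effective. This will always fix the sign in Theorem \ref{thm:pt}.

\section{Obstructions to moving rational curves}

In this section we bound the codimension of $Z_k(X)$ from below. We first prove an inequality on moduli spaces of stable objects, and then transport it by density. For $f:\PP^1\to M$, let $\Mor_f^{0}$ (resp.\ $\Mor_f^{0,\infty}$) be the space of morphisms which agree with $f$ at $0$ (resp.\ at $0$ and $\infty$).

\begin{prop}\label{prop:ineq}
Let $f:\PP^1\to M=M(v)$ be non-constant, of class $\alpha$. If $\dim_f\Mor_f^{0,\infty}=1$, then $e(\alpha)\leq\dim_f\Mor_f^0$.
\end{prop}

\begin{proof}
\emph{Step 1: a sheaf on $\PP^1\times\PP^1$.} Let $\cK$ be the relative $\RHom$ complex on $\PP^1\times\PP^1$, with fibre $\RHom(E_x,E_y)$ at $(x,y)$. Locally it is a complex of vector bundles $K^0\to K^1\to K^2$. The first map is injective, since $\Hom(E_x,E_y)=0$ for general $(x,y)$. Its cokernel has projective dimension at most one. Hence the cohomology sheaf $\cH:=\cH^1(\cK)$ has no non-zero subsheaf of finite length.

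Duality for $\pi$ gives $R\Gamma(\cK(-i-2,j))=\RHom(F_i,F_j)[-1]$. Thus
\begin{equation}\label{eq:hom}
\Ext^{<0}(F_i,F_j)=0,\qquad \Hom(F_i,F_j)=H^0(\cH(-i-2,j)).
\end{equation}
Let $\delta$ be an equation of the diagonal $\Delta$. The derived restriction $\cK|_\Delta$ has $\cH^0=\cO$ and $\cH^1=f^*T_M$. So the kernel $\cT\subset\cH$ of multiplication by $\delta$ is $\cO_\Delta(\Delta)=T_{\PP^1}$, and the restriction map $\res:\cH\to f^*T_M$ has kernel $\delta\cH$. On $\cT$, the map $\res$ is the obstruction to extending the identity of $E_x$ to first order. This is the Kodaira--Spencer map $df$, up to sign, and it is injective as a map of sheaves. Therefore $\cT\cap\delta\cH=0$, and $\delta$ acts injectively on $\cG:=\cH/\cT$.

\emph{Step 2: sections give deformations of $f$.} Let $0=\{T_1=0\}$ and $\infty=\{T_0=0\}$. For small $z\in\Hom(F_{j-1},F_j)$, replace $x_1$ by $x_1+z$ in \eqref{eq:beil}. By openness of stability, the cone defines a morphism $f_z\in\Mor^0_f$. The derivative of $z\mapsto f_z$ at the origin is the composition of $T_1z$ with the other two maps of the triangle. Those two maps induce the identification \eqref{eq:hom}, so the derivative is
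\begin{equation}\label{eq:der}
z\longmapsto\pm T_1\res(z)\in H^0(f^*T_M).
\end{equation}
Now take $\theta\in\Hom(F_j,F_j)$ and $z=\epsilon\theta x_1$, with $\epsilon\in\C$ small. The cones of $x_1$ and $(1+\epsilon\theta)x_1$ are isomorphic, so $f_z\in\Mor_f^{0,\infty}$. By hypothesis, $f_z$ is obtained from $f$ by rescaling $\PP^1$. Since $\res(\theta x_1)=\pm T_0\res(\theta)$, the section $T_0T_1\res(\theta)$ is the image under $df$ of a vector field vanishing at $0$ and $\infty$. In other words,
\begin{equation}\label{eq:tangent}
\res(\theta)\in df\big(H^0(T_{\PP^1}(-2))\big).
\end{equation}

\emph{Step 3: $H^0(\cG(s,t))=0$ for $s+t\leq-2$.} Let $y$ be a section. If $s+t=-2$, then $\cT(s,t)\cong\cO_{\PP^1}$ has no $H^1$, so $y$ lifts to $H^0(\cH(s,t))=\Hom(F_t,F_t)$. By \eqref{eq:tangent} the lift can be chosen in $\delta\cH$. Hence $y$ is a section of $\delta\cG$. The same holds if $s+t<-2$: multiply $y$ by all sections of the globally generated bundle $\cO(0,-2-s-t)$.

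Thus $y=\delta y'$ with $y'\in H^0(\cG(s-1,t-1))$, and we can iterate. By Krull's theorem $y$ vanishes near $\Delta$. As $\Delta$ is ample, the support of $y$ is finite. Since $\cG=\cH$ outside $\Delta$, we get $y=0$.

\emph{Step 4.} By Step 3 and $H^0(T_{\PP^1}(-3))=0$, we have $\Hom(F_j,F_{j-1})=0$. Since $\delta\cH\cong\cG(-1,-1)$, Step 3 also shows that \eqref{eq:der} is injective. Choose $j$ with $0\leq v(F_j)\cdot v<w$. By \eqref{eq:e}, \eqref{eq:hom} and Serre duality,
$$
e(\alpha)=\chi(F_{j-1},F_j)\leq\dim\Hom(F_{j-1},F_j)\leq\dim_f\Mor_f^0.\qedhere
$$
\end{proof}

\begin{prop}\label{prop:lower}
Let $(X,H)$ be very general, and let $Z$ be an irreducible component of $Z_k(X)$, of codimension $c$. There is $j\leq k$ such that $e(j\beta)\leq c+1$ and such that the rational curves of class $j\beta$ through a general point of $Z$ cover a subvariety of dimension at least $c$.
\end{prop}

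\begin{proof}
The Picard rank of $X$ is one. Let $j$ be minimal with $Z\subset Z_j(X)$. Choose a component $\mathbf H$ of $\Mor(\PP^1,X)$, of class $j\beta$, whose curves cover $Z$, and let $f\in\mathbf H$ be general. No rational curve of smaller degree passes through $f(0)$. By bend-and-break \cite[II.5]{Ko}, $\dim_f\Mor_f^{0,\infty}=1$.

The maps $\ev_0,\ev_\infty:\mathbf H_{\rm red}\to Z$ are dominant, and $\ev_0^*\sigma=\ev_\infty^*\sigma$. So $d\ev_\infty$ sends $\ker d\ev_0$ into the kernel of $\sigma|_Z$. This gives $\dim_f\Mor_f^0\leq c+1$. Equality holds, because $\dim\mathbf H\geq2n+1$ by Proposition \ref{prop:cmp}. Hence $\ev_\infty(\Mor^0_f)$ has dimension at least $c$.

Since $X$ is very general, $f$ lies on a component of the relative space of morphisms which dominates the polarized deformations of $X$. The conditions $\dim_f\Mor_f^{0,\infty}\leq1$ and $\dim_f\Mor_f^0\leq c+1$ are open on it. The polarized deformations which are birational to a generalized Kummer variety, or to a Hilbert scheme, are dense \cite[Corollary 1.2]{MPdens}. Each of them is isomorphic to some $X_v$, for a suitable Bridgeland stability condition (\cite[Section 3]{Y2}, \cite[Theorem 1.2]{BM}). Proposition \ref{prop:ineq} now gives $e(j\beta)\leq c+1$.
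\end{proof}

\section{Construction of rational curves}\label{sec:constr}

This section and the next one prove the following.

\begin{prop}\label{prop:upper}
For every $(X,H)$ and every $k$ we have $\codim Z_k(X)\leq c_k$.
\end{prop}

We may assume that $k=1$ or $c_k<c_{k-1}$. We write $e=e(k\beta)$ and $c=c_k=\max\{1,e-1\}$. Then $e(j\beta)\geq c+2$ for $0<j<k$.

\subsection{Explicit models}\label{ss:model}
Let $\rho$ be the residue of $\beta$. Consider the even positive definite lattice
$$
N=\Z v\oplus\Z b,\qquad v^2=w,\quad v\cdot b=\rho,\quad b^2=q(\beta)+\rho^2/w.
$$
We orient it by the unimodular alternating form with $[b,v]=1$. Let $b_1\in kb+\Z v$ satisfy $0\leq b_1\cdot v<w$, and put $b_0=v-b_1$. The computation \eqref{eq:e} gives $b_0\cdot b_1=e$. Consider the triangle with vertices $0,b_0,v$. A lattice point $p$ in it, other than a vertex, has $0<|[p,v]|<k$ and $0\leq p\cdot v\leq w$. Therefore
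\begin{equation}\label{eq:triangle}
p\cdot(v-p)\geq c+2\quad\text{for every such $p$.}
\end{equation}

Given a primitive linear form $\rk:N\to\Z$, choose a basis $a_1,a_2$ with $\rk a_1=1$, $\rk a_2=0$ and $[a_1,a_2]=1$. Take a surface $S$ with $\NS(S)=\Z h$, where $h$ is ample and $h^2=a_2^2$. Embed $N$ isometrically in $\widetilde\Lambda$ by
$$
a_1\mapsto(1,0,-a_1^2/2),\qquad a_2\mapsto(0,h,-a_1\cdot a_2).
$$
We call $S$ a \emph{model} of $N$. The algebraic part of $\widetilde\Lambda$ is the direct sum of the groups $N$ and $\Z\,\pt$. So $\bar b$ is primitive, and $(X_v,\pm\bar b)$ is a deformation of $(X,\beta)$ by Theorem \ref{thm:pt}. For a sheaf $F$ we write
$$
v(F)=a(F)-\varepsilon(F)\,\pt,\qquad a(F)\in N,\quad \varepsilon(F)\in\Z.
$$
The coordinates of $a(F)$ are the rank and the degree of $F$, where $c_1(F)=(\deg F)h$. For classes of positive rank, $[a,a']>0$ means that the slopes satisfy $\mu(a)<\mu(a')$.

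We will need models of three sublattices of $N$ as well. For $j=0,1$ write $b_j=m_jb_j'$, with $m_j>0$ and $b_j'$ primitive. Fix a real linear form on $N$ which is injective, and positive on $b_0$ and $b_1$. Choose $u_j\in N$ with
\begin{equation}\label{eq:u}
[u_j,b_j']=1,\qquad u_j\cdot b_j>b_j^2+1,
\end{equation}
and such that this form is positive on $u_j-b_j$. Adding a large multiple of $b_j'$ to any solution of the first equation achieves this. Put
$$
N'=\Z b_0\oplus\Z b_1,\qquad N_j=\Z u_j\oplus\Z b_j.
$$
Fix $C$ larger than the squares of $v$, $b_j$, $u_j$ and $u_j\pm b_j$. Call $a\in N$ \emph{small} if $a^2\leq C$.

\begin{lem}\label{lem:rk}
There is a linear form $\rk$ which is primitive on each of $N,N',N_0,N_1$, is positive on $b_j$ and $u_j-b_j$, and satisfies $|\rk a|>C+2$ for all small $a\neq0$.
\end{lem}

\begin{proof}
The inequalities hold for all forms of large norm in a narrow cone around the real form fixed above. The three sublattices have indices $k,m_0,m_1$, and $m_0,m_1$ are coprime. For each prime $\ell\mid km_0m_1$, choose a form on $N/\ell N$ which is non-zero on $v$, and also on $u_j$ if $\ell\mid m_j$. This is possible, since at most two vectors are involved. A primitive form on $N$ with these reductions is primitive on the sublattices. Every open cone contains infinitely many such forms.
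\end{proof}

We fix such a form, and models $S,S',S_0,S_1$ of $N,N',N_0,N_1$. Each sublattice carries the induced orientation and its own unimodular alternating form. The next lemma holds on all four surfaces.

\begin{lem}\label{lem:pure}
Let $F$ be a $\mu$-semistable torsion-free sheaf with $a(F)$ small. Then $\varepsilon(F)\geq0$, and $F$ is locally free if $\varepsilon(F)=0$.
\end{lem}

\begin{proof}
For the inequality, a Jordan--H\"older filtration reduces us to the $\mu$-stable case. Then $-2\leq v(F)^2=a(F)^2+2\varepsilon(F)\rk F$, and $\rk F>C+2$ forces $\varepsilon(F)\geq0$. For the second claim, use $\varepsilon(F)=\varepsilon(F^{\vee\vee})+\operatorname{length}(F^{\vee\vee}/F)$.
\end{proof}

In particular, if $a$ is small, primitive and of positive rank, then $M(a)$ consists of $\mu$-stable vector bundles.

\subsection{Stability of extensions}

\begin{lem}\label{lem:stable}
On $S$ or on $S'$, let $\cB_0,\cB_1$ be families of $\mu$-semistable bundles with Mukai vectors $b_0,b_1$, over a smooth irreducible base $T$. Suppose that $\sigma_{\cB_0}+\sigma_{\cB_1}$ has rank greater than $w-2c$. Then, for the general pair $(B_0,B_1)$ of the family, every non-split extension
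$$0\to B_1\to E\to B_0\to0$$
is $\mu$-stable.
\end{lem}

\begin{proof}
Suppose that $E$ is not $\mu$-stable. Its rank and degree are coprime, so it is unstable. Take a filtration $0=E_0\subset\dots\subset E_s=E$ with torsion-free $\mu$-stable factors of non-increasing slopes. Put $p_i=a(E_i)$ and $d_i=p_i-p_{i-1}$.

For $0<i<s$, the point $p_i$ lies strictly above the segment $[0,v]$ in the rank--degree plane. Applying semistability to $E_i\cap B_1$ and to the image of $E_i$ in $B_0$, we see that $p_i$ lies in the triangle $0,b_0,v$. If $p_i=b_0$, then $E_i\to B_0$ is an isomorphism in codimension one between locally free sheaves, and the extension splits. So \eqref{eq:triangle} applies to each $p_i$. Moreover the $d_i$ are small. As $\varepsilon(E)=0$, Lemma \ref{lem:pure} shows that $E_i/E_{i-1}$ has Mukai vector $d_i$.

The vector $d_{i+1}$ lies in the cone spanned by $p_i$ and $v-p_i$. Both of these pair positively with $p_i$, so $p_i\cdot d_{i+1}\geq1$. This means $(p_i^2+2)+(d_{i+1}^2+2)\leq p_{i+1}^2+2$, and therefore
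$$
\sum_{i=1}^s(d_i^2+2)\leq p_{s-1}^2+d_s^2+4=w+4-2\,p_{s-1}\cdot(v-p_{s-1})\leq w-2c.
$$
If the lemma were false, such extensions and filtrations would exist in a flat family over a smooth variety dominating $T$. By additivity, $\sigma_{\cB_0}+\sigma_{\cB_1}$ would then have rank at most $w-2c$.
\end{proof}

A line in $\PP\Ext^1(B_0,B_1)$ carries a family
\begin{equation}\label{eq:line}
0\to B_1\boxtimes\cO(1)\to\cE\to B_0\boxtimes\cO\to0.
\end{equation}
In the situation of the lemma it defines a morphism $\PP^1\to M(v)$ of class $\bar b_1\neq0$. On $S$ this class is $k\bar b$.

\begin{proof}[Proof of Proposition \ref{prop:upper} for $e\geq2$]
Gieseker stable sheaves on $S$ with Mukai vector $b_j$ exist, and form a symplectic variety of dimension $b_j^2+2$ \cite{Y1,KLS}. They are bundles by Lemma \ref{lem:pure}. Let $T$ be \'etale over the product of the two varieties, and carry universal families. Its dimension is $w+4-2e>w-2c$. After shrinking $T$, all non-split extensions are stable, and $\Ext^1(B_0,B_1)$ has constant dimension $e'\geq-\chi(B_0,B_1)=e$.

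The resulting $\PP^{e'-1}$-bundle over $T$ maps to $M(v)$. The map is finite on the fibres, and it pulls the symplectic form back to that of $T$. So it is generically finite. Its image has codimension $2e-e'-1$, and the kernel of $\sigma$ on the image has dimension $e'-1$. By Remark \ref{rmk:form} we get $e'=e$, and the codimension is $c$.

For the family \eqref{eq:line} we have $F_{-1}=B_1$ and $F_{-2}[1]=B_0$. After a small deformation of the morphism $\PP^1\to M(v)$, these two objects still form a pair parametrized by $T$. By \eqref{eq:beil}, the deformed morphism is again given by a line of extensions. So these stable maps fill a component of dimension at most $(w+4-2e)+2(e-2)=\dim M(v)-2$. On $X_v$ we obtain a component of dimension $2n-2$ which covers a locus of codimension $c$. Corollary \ref{cor:deform} finishes the proof.
\end{proof}

\section{Uniruled divisors}\label{sec:div}

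We now assume $e\leq1$, so that $c=1$. The existence of a pencil of extensions is then a determinantal condition on $(B_0,B_1)$. We attach an intersection number to it. We show that this number is positive on $S'$, where $\bar b_1$ is primitive, and then compare it with the corresponding number on $S$.

\subsection{Examples}
The curves in the next lemma are those of \cite{MP,MPerr,CMP}. We include the argument in order to cover the exact range that we need.

\begin{lem}\label{lem:prim}
Let $\alpha\in H_2(X,\Z)$ be a primitive Hodge class with $q(\alpha)>0$ and $e(\alpha)\leq2$. For one choice of the sign, the genus zero stable maps of class $\pm\alpha$ cover a divisor of $X$.
\end{lem}

\begin{proof}
Normalize the residue of $\alpha$ so that $0\leq\rho\leq w/2$. Let $(\Sigma,L)$ be a general primitively polarized abelian or $K3$ surface with $L^2=2p-2=q(\alpha)+\rho^2/w$. Let $Y$ be $K_n(\Sigma)$ or $\Sigma^{[n]}$, and let $r_n$ be the class of a general exceptional curve of its Hilbert--Chow morphism. By Theorem \ref{thm:pt} and Corollary \ref{cor:deform}, it suffices to find on $Y$ a component of dimension $2n-2$, of class $L-\rho r_n$, which covers a divisor.

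The hypothesis says that $\rho\leq2p$. Put $g=\lceil\rho/2\rceil$ in the $K3$ case and $g=\max\{2,\lceil\rho/2\rceil\}$ in the abelian case. Then $g\leq p$, and $g+1$ does not exceed the length of the subschemes parametrized by $Y$. There is a $g$-dimensional family of integral nodal curves of class $L$ and geometric genus $g$ (\cite{Ch}, \cite[Theorem 1.1]{KLM}). One of them passes through $g$ general points of $\Sigma$. On its normalization, $g+1$ general points move in a base point free pencil. Adding general fixed points, and translating in the abelian case, we get rational curves $R$ which cover a divisor of $Y$. By Riemann--Hurwitz their class is $L-2gr_n$.

We attach $2g-\rho$ exceptional curves to $R$, at distinct branch points of the pencil. In the $K3$ case we need at most one, and only when $g\geq1$. In the abelian case we need at most four. There are at least four, because the pencil varies on a fixed curve of genus at least two, while covers with three branch points are rigid. As $R$ varies, each branch point describes a subvariety of the exceptional divisor on which $\sigma$ has rank $2n-2$. In general it therefore corresponds to a subscheme with a single double point, and lies on a unique exceptional curve.

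Consider a component of the space of stable maps which contains the resulting family. Its general member consists of a central curve, of primitive class $L-mr_n$, and of some exceptional tails. By Remark \ref{rmk:form}, the central curves depend on $2n-2$ parameters. Each of them meets the exceptional divisor in a finite set, so there are finitely many choices for the tails. Hence the component has dimension $2n-2$.
\end{proof}

\begin{rmk}\label{rmk:one}
In one of our models, let $a$ be primitive of positive rank, and put $\lambda(F)=[a(F),a]$. This is additive in $F$. If $\rk F>0$, then $\lambda(F)=\rk F\cdot\rk a\cdot(\mu(a)-\mu(F))$. If $F$ is a torsion sheaf, then $\lambda(F)\leq0$, with equality only when $F$ has finite length. Consequently, if $\lambda(F)=1$ and $\lambda\geq1$ on all non-zero subsheaves of $F$, then $F$ is $\mu$-stable. We will also use that the quotient of a torsion-free sheaf by a locally free subsheaf has no non-zero subsheaf of finite length.
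\end{rmk}

\begin{lem}\label{lem:level}
On $S'$, let $f:\PP^1\to M(v)$ be non-constant. Then $[a(F_0),v]\geq1$. If $f$ has class $\bar b_1$, then it is given by a line in $\PP\Ext^1(B_0,B_1)$, for a unique pair $(B_0,B_1)\in M(b_0)\times M(b_1)$.
\end{lem}

\begin{proof}
Put $\lambda=[a(\cdot),v]$. The family $\cE$ is a vector bundle, so $P_j=\pi_*\cE(j)$ is locally free. Let $G_j=R^1\pi_*\cE(j)$. For $t\in\PP^1$ we have exact sequences
$$
0\to P_{j-1}\to P_j\to E_t\to G_{j-1}\to G_j\to0.
$$
The images $I_j\subset E_t$ of the $P_j$ increase with $j$. Since $P_j=0$ for $j\ll0$ and $G_j=0$ for $j\gg0$, we get $\lambda(F_0)=\sum_j\lambda(I_j)$. By stability $\lambda(I_j)\geq0$, with equality only if $I_j=0$ or $E_t/I_j$ has finite length. Let $i$ be the first index with $P_i\neq0$, so that $P_i\cong I_i$. If $\lambda(P_i)=0$, then $E_t\cong P_i$ for all $t$, and $f$ is constant. This proves the inequality.

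Suppose that $f$ has class $\bar b_1$. Then $\lambda(F_0)=1$. So $\lambda(P_i)=1$, and $P_i$ is $\mu$-stable by Remark \ref{rmk:one}. The quotients $E_t/I_j$ with $j>i$ have finite length, so $G_i$ has some finite length $\ell$. We have $v(P_i)=v(F_i)+\ell\,\pt$ with $v(F_i)\in b_1+\Z v$. Comparing ranks gives $v(F_i)=b_1$, and Lemma \ref{lem:pure} gives $\ell=0$.

Put $B_1=P_i$ and $B_0=G_{i-1}=E_t/B_1$. A subsheaf of $B_0$ of smaller rank has a preimage in $E_t$ with $\lambda\geq1$, so it has $\lambda\geq0$ itself. As $\lambda(B_0)=-1$, the sheaf $B_0$ is torsion-free and $\mu$-stable. The triangle \eqref{eq:beil} for $j=i$ is now a twist of \eqref{eq:line}. The pair is unique because it is recovered from \eqref{eq:line} as $(F_{-2}[1],F_{-1})$.
\end{proof}

\subsection{Tautological invariants}

\begin{defn}
Let $a$ be a Mukai vector of rank $r>0$ on a surface $S$. A \emph{weighted family of type $a$} consists of a projective scheme $Y$, a flat family $\cB$ over $Y$ of $\mu$-semistable sheaves with Mukai vector $a$, and a cycle class $\gamma\in A_{a^2+2}(Y)_\Q$. Put
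$$
\kappa(\cB)=\ch(\cB)\exp\Big(-\frac{c_1(a)+c_1(\cB|_{\{s\}\times Y})}{r}\Big)\in H^*(S\times Y,\Q),
$$
where $s\in S$ is any point. The \emph{invariants} of the family are the classes $\tau_m\in H^*(S^m,\Q)$, for $m\geq1$, obtained by multiplying the $m$ pull-backs of $\kappa(\cB)$ to $S^m\times Y$ and integrating over $\gamma$.
\end{defn}

The invariants record the integrals over $\gamma$ of all products of K\"unneth components of $\kappa(\cB)$. The class $\kappa$ does not change under twists by line bundles from $S$ or $Y$. In particular it is defined on $S\times M(a)$ whenever all semistable sheaves are stable, by means of a quasi-universal family. So $M(a)$, with its fundamental class, has invariants. They are those of a weighted family: take a smooth finite cover $Y\to M(a)$ carrying a universal sheaf, and $\gamma=[Y]/\deg$. A general complete intersection of high degree in a Brauer--Severi variety provides such a cover.

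By an \emph{isomorphism} $H^*(S,\C)\to H^*(\tilde S,\C)$ we mean one of graded rings which preserves the integral. The group $G$ of automorphisms is $SL(H^1)$ for an abelian surface and $O(H^2)$ for a $K3$ surface. It acts on $H^2$ through $SO_6$ or $O_{22}$. By Witt's theorem, any isometry between non-degenerate subspaces of dimension at most two of the groups $H^2$ is induced by an isomorphism.

\begin{lem}\label{lem:univ}
Let $S,\tilde S$ be two surfaces of the same kind, with $\NS(S)=\Z h$ and $\NS(\tilde S)=\Z\tilde h$. Let $a=(r,xh,s)$ and $\tilde a=(r,\tilde x\tilde h,\tilde s)$ have the same positive square, with $r>0$ prime to $x$ and $\tilde x$. Then every isomorphism carries the invariants of $M(a)$ to those of $M(\tilde a)$.
\end{lem}

\begin{proof}
We follow the standard deformation argument, as in \cite[Section 6.2]{HL} and \cite{Y1}. Consider the irreducible family of all primitively polarized surfaces of degree $h^2$. Over the open set where semistable sheaves of class $a$ are stable, the relative moduli space is smooth and projective. There the invariants are locally constant. They are thus fixed by the monodromy group, and by its Zariski closure, which is the stabilizer $G_h\subset G$ of $h$.

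There is $C_0\geq2$, depending only on $r$ and $a^2$, such that all walls for $\mu$-stability have the form $\zeta^\perp$ with $-C_0\leq\zeta^2<0$ \cite[Section 4.C]{HL}. Choose integers $y,i,m$ with
$$
y\equiv x\ (\mathrm{mod}\ r),\qquad y\geq2r^2,\qquad 0\leq i<r,\qquad C_0<m\leq y^2/4r^2.
$$
Deform $(S,h)$ to a surface with $\NS=\Z h\oplus\Z l$, where $h\cdot l=i$ and $l^2=-2m$. The class $h_1=yh+rl$ is primitive. Let $l_0$ be the projection of $l$ to $h^\perp$, and let $R=-l_0^2=2m+i^2/h^2$. The classes between $h$ and $h_1$ are proportional to $h+tl_0$ with $0\leq t\leq r/y$, and for such $t$ we have $t^2R\leq1$. A non-zero integral class $\zeta$ orthogonal to one of them has a non-zero integer coefficient $z$ along $l_0$, and
$$
\zeta^2=-z^2R\,(1-t^2R/h^2)\leq-R/2<-C_0.
$$
So $h$ and $h_1$ are ample and lie in the same chamber. Twisting by a line bundle identifies $M(a)$ with a moduli space $M(r,h_1,s_1)$ for the polarization $h_1$.

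It follows first that the invariants are fixed by both $G_h$ and $G_{h_1}$. These two subgroups generate $G$, because the Lie algebra of $G_h$ is a maximal subalgebra and $G_h$ meets every component of $G$.

Secondly, $h_1^2=y^2h^2+2r(yi-rm)$. For fixed $y$, the number $yi-rm$ takes every integer value in $[ry-y^2/4r,\,-rC_0)$. The resulting ranges of $h_1^2$ for $y$ and $y+r$ overlap when $y$ is large. So $h_1^2$ can be any large integer congruent to $a^2$ modulo $2r$. Choosing the same value for $S$ and $\tilde S$, we reach the same irreducible family of moduli spaces from both sides. Hence one isomorphism matches the invariants, and by $G$-invariance all of them do.
\end{proof}

On $S$ the vectors $b_j$ need not be primitive. The next lemma provides a substitute for their moduli spaces.

\begin{lem}\label{lem:pairs}
For $j=0,1$ there is a weighted family of vector bundles of type $b_j$ on $S$ with the following property. Every isomorphism $H^*(S,\C)\to H^*(S',\C)$ carries its invariants to those of the moduli space $M(b_j)$ on $S'$.
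\end{lem}

\begin{proof}
In this proof we drop the index from $b_j,b_j',u_j$. Put $t=u+b$ and $\lambda=[a(\cdot),b']$. Then $\lambda(u)=\lambda(t)=1$, so $u$ and $t$ are primitive.

\emph{Step 1: the construction.} Fix $U\in M(u)$. Let $T\in M(t)$, and let $U\to T$ be a non-zero map. All non-zero subsheaves of $U$ and $T$ have $\lambda\geq1$. Applying this to the kernel and the image shows that the map is injective. It also shows that all subsheaves of the cokernel $B$ have $\lambda\geq0$. By Remark \ref{rmk:one} and Lemma \ref{lem:pure}, $B$ is a $\mu$-semistable bundle.

Let $Y_0\to M(t)$ be a smooth finite cover with a universal bundle $\cT$. As $\Ext^2(U,T)=\Hom(T,U)^*=0$, the relative $\RHom(U,\cT)$ is represented by a map of bundles $K^0\to K^1$ on $Y_0$. Let $Y\subset\PP(K^0)$ be the zero scheme of the induced section of $K^1(1)$. Its localized top Chern class $[Y]^{\rm vir}$ has dimension $(b^2+2)+(u\cdot b-1)$. On $S\times Y$ we have an exact sequence of bundles
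$$
0\to U\boxtimes\cO(-1)\to\cT\to\cB\to0.
$$
Put $\eta=c_1(\cO(1))+c_1(\cT|_{\{s\}\times Y})/\rk t$ and
$$
\gamma=\eta^{\,u\cdot b-1}\cap[Y]^{\rm vir}/\deg(Y_0/M(t)).
$$

\emph{Step 2: change of model.} Let $\xi=c_1(t)/\rk t-c_1(u)/\rk u\in H^2(S,\Q)$. The class $\kappa(\cB)$ is the normalization of $\kappa(\cT)-\kappa(U)\exp(-\xi-\eta)$, and $\kappa(U)$ is determined by $\rk u$ and $u^2$. The push-forwards to $Y_0$ of the classes $\eta^i\cap[Y]^{\rm vir}$ are Segre classes of a rational twist of $K^0-K^1$. By Grothendieck--Riemann--Roch, this twist has Chern character $\int_S\kappa(U)^\vee\exp(\xi)\,\kappa(\cT)\operatorname{td}(S)$. So the invariants of $(Y,\cB,\gamma)$ are obtained from $\xi$ and from the invariants of $M(t)$ by formulas which depend only on the ranks and the scalar products of $u$ and $t$. The same numbers determine $\xi^2=(t/\rk t-u/\rk u)^2>0$.

The construction can be repeated on the model $S_j$ of $N_j$, where $b$ is primitive. Choose an isomorphism $H^*(S,\C)\to H^*(S_j,\C)$ which matches the two classes $\xi$. By Lemma \ref{lem:univ} for $M(t)$, it matches the invariants of the two weighted families. We show below that on $S_j$ they are a non-zero multiple of the invariants of $M(b)$. After rescaling $\gamma$, the lemma then follows from Lemma \ref{lem:univ} for $M(b)$ on $S_j$ and $S'$.

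\emph{Step 3: computation on $S_j$.} We take $U$ general, and claim that $\Hom(U,B)=0$ for all $B\in M(b)$. A non-zero map $U\to B$ has a non-zero kernel $K$, since $\rk u>\rk b$. Its image has $\lambda\geq0$ and $\lambda(K)\geq1$, so both are equalities. Hence $K$ is $\mu$-stable and the cokernel has finite length. By Lemma \ref{lem:pure} for $K$, this length is zero and $K\in M(u-b)$. If such a map existed for general $U$, additivity of Mukai's form would give
$$
u^2+2\leq\big((u-b)^2+2\big)+(b^2+2),
$$
against \eqref{eq:u}. This proves the claim.

The spaces $\PP\Ext^1(B,U)$ therefore form a $\PP^{u\cdot b-1}$-fibration $P\to M(b)$. Let $T$ be a non-split extension of $B$ by $U$. Its subsheaves have $\lambda\geq0$. A non-zero subsheaf with $\lambda=0$ would map isomorphically to $B$ in codimension one, and its reflexive hull would split the extension. So $T$ is $\mu$-stable.

It follows that the natural map $Y\to P$ is finite and surjective. Thus $Y$ has the expected dimension, and $[Y]^{\rm vir}=[Y]$. The class $\eta$ comes from $P$, and has degree $-\rk b/\rk t\neq0$ on the lines in the fibres. So $\gamma$ pushes forward to a non-zero multiple of $[M(b)]$. Since $\kappa(\cB)$ is pulled back from $S_j\times M(b)$, we are done.
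\end{proof}

\subsection{The intersection number}
Let $(Y_j,\cB_j,\gamma_j)$, for $j=0,1$, be weighted families of bundles of type $b_j$, both on $S$ or both on $S'$. Since $\mu(b_0)>\mu(b_1)$, we have $\Hom(B_0,B_1)=0$ for all pairs. So the relative $\RHom(\cB_0,\cB_1)[1]$ is represented by a map of bundles $L^0\to L^1$ on $Y_0\times Y_1$, with $\rk L^0-\rk L^1=e$. Its fibrewise kernel is $\Ext^1(B_0,B_1)$. The locus
$$
W=\{\dim\Ext^1(B_0,B_1)\geq2\}
$$
has expected codimension $2(2-e)$. Capping its localized Thom--Porteous class \cite[Section 14.4]{Fu} with $\gamma_0\times\gamma_1$ gives a cycle class $D$ on $W$, of dimension
$$
b_0^2+b_1^2+4-2(2-e)=w.
$$
For a degree two class $x$ on the surface with $x\cdot h=0$, let $\theta(x)\in H^2(Y_0\times Y_1,\C)$ be the degree two part of the integral of $x\cdot(\kappa(\cB_0)+\kappa(\cB_1))$ over the surface. Let $\omega$ be a holomorphic $2$-form on the surface with $\int\omega\bar\omega=1$, and put
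$$
\nu=\int_D\theta(\omega+\bar\omega)^w.
$$
On a smooth projective variety mapping to $Y_0\times Y_1$, the class $\theta(\omega)$ is a fixed non-zero multiple of the class of $\sigma_{\cB_0}+\sigma_{\cB_1}$ \cite[Chapter 10]{HL}. Call a subvariety \emph{effective} if this form has rank at least $w$ on it. The integral of $\theta(\omega+\bar\omega)^w$ over a $w$-dimensional subvariety is positive if the subvariety is effective, and zero otherwise.

\begin{lem}\label{lem:positive}
For the moduli spaces $M(b_0)$ and $M(b_1)$ on $S'$ we have $\nu>0$.
\end{lem}

\begin{proof}
Let $T$ be an effective component of $W$. By Lemma \ref{lem:stable} and Remark \ref{rmk:form}, the lines of extensions over its general points cover a divisor of $M(v)$, and their images depend on $w$ parameters. Their class is primitive, so they map birationally onto their images. By Lemma \ref{lem:level}, each image determines $(B_0,B_1)$. Hence $\dim T=w$, which is the expected dimension, and $T$ appears in $D$ with positive multiplicity. The other components of $W$ contain no effective subvariety, and contribute zero to $\nu$.

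It remains to find an effective component. By Lemma \ref{lem:prim}, the stable maps of class $\pm\bar b_1$ cover a divisor of $X_v$, hence of $M(v)$. In $N'$ we have $[b_1,v]=1$. By Lemma \ref{lem:level} the sign is $+$, these stable maps are irreducible, and they are lines of extensions over points of $W$. By Remark \ref{rmk:form}, some component of $W$ is effective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper} for $e\leq1$]
Take on $S$ the weighted families of Lemma \ref{lem:pairs}. The Thom--Porteous polynomial in the Chern classes of $L^1-L^0$ is invariant under twists by line bundles, hence under rational twists. By Grothendieck--Riemann--Roch, $\nu$ is therefore given by a universal formula in the invariants of the two families and in the two classes
$$
\omega+\bar\omega,\qquad c_1(b_0)/\rk b_0-c_1(b_1)/\rk b_1.
$$
These classes are orthogonal. Their squares are positive, and are the same on $S$ and on $S'$. So they are matched by an isomorphism $H^*(S,\C)\to H^*(S',\C)$. By Lemmas \ref{lem:pairs} and \ref{lem:positive}, we get $\nu>0$ on $S$.

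Thus $W$ contains an effective subvariety. By Lemma \ref{lem:stable} and Remark \ref{rmk:form}, the lines of extensions over it give maps of class $k\bar b$ which cover a divisor of $M(v)$. So maps of this class cover a divisor of $X_v$. The normalizations of their images have class $j\bar b$ for some $j\mid k$. By Remark \ref{rmk:form} they fill a component of dimension $2n-2$. We conclude by Corollary \ref{cor:deform}.
\end{proof}

\section{Applications}

\subsection{Proofs of Theorem \ref{thm:locus} and Corollary \ref{cor:voisin}}
Put all the members of a connected component of the moduli space in a projective family $\mathcal X\to B$ with irreducible base. By properness of the spaces of stable maps, the sets $Z_k(X)$ are the fibres of a closed subset of $\mathcal X$.

\begin{proof}[Proof of Theorem \ref{thm:locus}]
The inequality is Proposition \ref{prop:upper}. For very general $X$, the opposite inequality follows from Proposition \ref{prop:lower} and from the fact that $X$ is not uniruled. By semicontinuity, equality holds on a Zariski open subset of $B$.
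\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:voisin}]
Put $i=c_k$. Let $\Gamma\subset\mathcal X\times_B\mathcal X$ be the closed set of pairs of points which lie on the image of a genus zero stable map of degree at most $k\,H\cdot\beta$. Let $\mathcal Y\subset\mathcal X$ be the closed set over which the fibres of the first projection of $\Gamma$ have dimension at least $i$. The fibre of $\mathcal Y$ over the point corresponding to $X$ is contained in $S_iX$. By Theorem \ref{thm:locus} and Proposition \ref{prop:lower}, it has dimension at least $2n-i$ for very general $X$, hence for all $X$. The inequality $\dim S_iX\leq2n-i$ is \cite[Theorem 1.3]{V}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:divisor}}
We have $c_k=1$ exactly when $k\geq k_0$, which gives (ii). A very general $X$ has Picard rank one, so $Z_{k_0}(X)$ contains a member of some $|mH|$. One value of $m$ works on a Zariski dense subset of $B$. Limits of these divisors remain in $Z_{k_0}$, and this gives (i).

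For the upper bound in (iii), let $d=w\,q(\beta)$ be the determinant of the lattice $N$ of Section \ref{ss:model}. By Dirichlet's approximation theorem there is $a\in N$ such that $j=[a,v]$ and $\rho'=|a\cdot v|$ satisfy
$$
1\leq j\leq w^{3/4},\qquad \rho'<w^{1/4}.
$$
From $\rho'^2+j^2d=w\,a^2\geq2w$ we get $j^2d>w$, so $jd>\sqrt w$. Let $m$ be the least positive integer with $mj^2d\geq\rho'w$. The residue of $mj\beta$ is within $m\rho'$ of a multiple of $w$. Hence $e(mj\beta)\leq m\rho'-m^2j^2d/w\leq0$, and
$$
k_0\leq mj\leq j+\frac{\rho'w}{jd}\leq2w^{3/4}.
$$

For the lower bound, let $s\geq3$ be an integer and $t=s^2+1$. Take $N=\Z^2$ with the form $2(x^2+y^2)$, and $v=(t,s)$. Then $w=2(t^2+s^2)\leq4s^4$. In both series the pair $(N,v)$ comes from a polarized variety: take a model, and deform $(X_v,\bar b)$ to Picard rank one. By \eqref{eq:e}, $k_0$ is the least positive value of $ty-sx$ on the integer points with
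$$
0\leq tx+sy\leq t^2+s^2,\qquad x(t-x)+y(s-y)\leq1.
$$
Consider such a point with $ty-sx>0$.
\begin{itemize}
\item If $x<0$, then $y\geq t/s>s$, so $ty-sx>st$.
\item If $x=0$, then $y\geq s$, so $ty-sx\geq st$.
\item If $0<x<t$, then $y>0$ and $y(y-s)\geq t-2=s^2-1$. So $y\geq3s/2$ and $ty-sx>st/2$.
\item If $x\geq t$, then $y\leq s$ and $ty-sx\leq0$, which is excluded.
\end{itemize}
Therefore $k_0\geq s^3/2\geq w^{3/4}/6$. \qed

\end{document}
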